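# Homogeneity of homology manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact connected generalized $n$-manifold with the disjoint disks property, $n\ge 6$, is homogeneous, and that the $\alpha$-approximation and cell-like approximation theorems hold for these spaces. In particular, homogeneous generalized manifolds of every index occur in the homotopy type of each closed simply connected $n$-manifold, $n\ge6$.

A *generalized $n$-manifold* is a Euclidean neighborhood retract (ENR) $X$ whose local homology groups agree at every point with those of $\mathbb R^n$. To a connected one Quinn [Q2] attached an index $I(X)\in 1+8\mathbb Z$. The index can be computed on any nonempty open subset and is preserved by cell-like maps. For $n\ge5$ it equals $1$ exactly when $X$ is a cell-like image of a manifold. Bryant, Ferry, Mio, and Weinberger [BFMW1, BFMW2] realized every index in the homotopy type of every closed simply connected $n$-manifold, $n\ge6$.

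The following condition rules out the familiar kinds of singularity.

**Disjoint disks property** (DDP). Any two maps $D^2\to X$ can be approximated arbitrarily closely by maps with disjoint images.

By Edwards' theorem [E], a generalized manifold of dimension at least five with DDP and index $1$ is a manifold. For any other index there are no Euclidean charts, and so no evident source of homeomorphisms. Nevertheless, [BFMW1] proposed the following.

**Homogeneity conjecture.** The homeomorphism group of a connected generalized $n$-manifold with DDP, $n\ge5$, acts transitively.

Write $\mathcal D_n$ for the class of compact connected generalized $n$-manifolds with DDP. Our first theorem proves the conjecture for this class when $n\ge 6$.

**Theorem 1.** *Every $X\in\mathcal D_n$, $n\ge6$, is homogeneous.*

**Corollary 1.** *Let $M$ be a closed simply connected $n$-manifold, $n\ge6$. Every integer congruent to $1$ mod $8$ is the index of a compact homogeneous generalized $n$-manifold homotopy equivalent to $M$. Hence the Bing–Borsuk conjecture* [BB], *that homogeneous ENRs are manifolds, fails in every dimension $n\ge6$.*

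Indeed, by [BFMW3] the examples of [BFMW2] are cell-like images of members of $\mathcal D_n$, and Theorem 1 applies to these. The correction to [BFMW2] (see also [HLWW]) concerns the existence of a topological reduction of the Spivak fibration, which is automatic in the homotopy type of $M$. Our theorems themselves use no surgery theory.

The existence of spaces as in Corollary 1 was announced by Bryant and Ferry [BF]. We understand that their approach also involves a form of $\alpha$-approximation, but we know of no published proof. Theorem 1 applies to all members of $\mathcal D_n$, however they are constructed. That question is listed as open in [LV].

The homeomorphisms come from an approximation theorem. Given a map $p$ from $Y$ to a metric space $Z$, an *$\varepsilon$-homotopy over $Z$* is a homotopy in $Y$ whose tracks have $p$-images of diameter at most $\varepsilon$. A map $f:X\to Y$ is an *$\varepsilon$-equivalence over $Z$* if it has an inverse up to such homotopies, those in $X$ being measured by $pf$. We omit "over $Z$" when $p$ is the identity.

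**Theorem 2.** *For $Y\in\mathcal D_n$, $n\ge6$, and $\varepsilon>0$ there is a $\delta>0$ such that every $\delta$-equivalence $X\to Y$ with $X\in\mathcal D_n$ lies within $\varepsilon$ of a homeomorphism.*

**Corollary 2.** *A cell-like map between members of $\mathcal D_n$, $n\ge6$, is a uniform limit of homeomorphisms.*

For manifolds these are theorems of Chapman–Ferry [CF] and Edwards [E]. For compact spaces of dimension at least six, Theorem 2 answers Problem 9.1 of [Q3], and Corollary 2 is the second half of the revised resolution conjecture of [BFMW1]. Both rest on the following statement, in which control over a quotient is improved to control over the space itself.

**Theorem 3.** *For $Z\in\mathcal D_n$, $n\ge6$, and $\varepsilon>0$ there is a $\delta>0$ with the following property. Let $X,Y\in\mathcal D_n$, let $\chi:Y\to Z$ be cell-like, and let $f:X\to Y$ be a $\delta$-equivalence over $Z$. Then for every $\mu>0$, $f$ is $\varepsilon$-homotopic over $Z$ to a $\mu$-equivalence over $Y$.*

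We do not obtain the whole homogeneity conjecture, nor the $s$-cobordism conjecture of [BFMW1].

**Problem.** Extend Theorems 1 and 2 to dimension five and to noncompact spaces.

***Remarks on the proof.*** We map $Y$ to a cubical complex with highly connected fibers and improve $f$ in one coordinate at a time. In that coordinate the homology kernel of $f$ is represented by a mapping telescope of about half the dimension of $X$. We embed the telescope up to homotopy and drag it to the bottom of the coordinate interval. This kills the kernel at all levels at once, while control in the other coordinates deteriorates by only a fixed factor. In dimension five the telescope would have codimension two, and the argument fails.

Theorem 3 follows by moving the control map, in small steps, from one that factors through $Z$ to one that nearly separates the points of $Y$. Homeomorphisms are then obtained by going back and forth.

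The single-coordinate step is a controlled relative of Browder's codimension-one splitting theorem, and Lemma 3 adapts Stallings' embedding of homotopy types [St]. The use of highly connected maps in a back-and-forth argument goes back to Bestvina's work on Menger manifolds [Be].

Throughout, $n\ge6$ and
$$k=\lfloor (n-3)/2\rfloor,\qquad d=k+1,\qquad s=2d+2-n .$$
Thus $s\in\{0,1\}$, $s+1\le k$, and $d+1\le n-3$.

***Results used.*** A map $f:X\to Y$ is *$UV^k(\varepsilon)$ over $Z$* if the following holds. Whenever $(P,P_0)$ is a compact polyhedral pair of dimension at most $k+1$ and $\alpha:P\to Y$ has a lift on $P_0$, that lift extends to $\bar\alpha:P\to X$ with $f\bar\alpha$ $\varepsilon$-homotopic to $\alpha$ over $Z$, rel $P_0$. An $\varepsilon$-equivalence has this property, with $\varepsilon$ multiplied by a universal constant. Both notions survive $\varepsilon$-homotopies at a similar cost. A *$UV^k$-map* is one which is $UV^k(\varepsilon)$ over $Y$ for all $\varepsilon$.

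(A) [La] A $UV^k$-map of compact ANRs is $(k+1)$-connected over every open set. A map of compact ANRs is cell-like if and only if it is an $\varepsilon$-equivalence for all $\varepsilon$.

(B) [BFM] There is a constant $C_0=C_0(k)$ with the following property. Let $X\in\mathcal D_n$, and let $Y$ be a compact connected ENR mapping to a metric space $Z$. Every map $X\to Y$ which is $UV^k(\varepsilon)$ over $Z$ is $C_0\varepsilon$-homotopic over $Z$ to a $UV^k$-map.

(C) [Ch] Let $Q$ be the Hilbert cube. For a compact ANR $Z$, the product $Z\times Q$ is homeomorphic to $B\times Q$ for some compact polyhedron $B$. Cell-like maps between such products are limits of homeomorphisms.

(D) The eventual Hurewicz theorem [Q1, §5]. For each $j$ there is an $m$ with the following property. Suppose each of $m$ composable maps of pairs is trivial on $\pi_0$ and $\pi_1$ of both spaces, and zero on relative homology through degree $j$. Then the composite compresses every map of a polyhedral pair of dimension at most $j$ into the subspace.

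***General position.*** Let $X\in\mathcal D_n$. A compact set $A\subset X$ is *tame* if maps $D^2\to X$ can be approximated by maps missing $A$. A $\sigma$-compact set is tame if its compact subsets are. By Baire's theorem, countable unions of tame sets are tame.

If $A$ is tame and $\dim A\le a\le n-3$, then generic maps into $X$ of compacta of dimension less than $n-a$ miss $A$. This standard fact follows from duality, which gives $H_j(U,U-A)=0$ for $j<n-a$ and all open $U$, and the local Hurewicz theorem. Compare [Br], which also contains results like the next lemma. Negative dimension means empty.

**Lemma 1.** *Let $(P,P_0)$ be a compact metric pair, and let $P'=P-P_0$ have dimension at most $e$, where $2\le e\le n-3$. Let $A\subset X$ be tame of dimension at most $a$. For a generic extension $\omega:P\to X$ of a given map on $P_0$:*

(a) *$\omega(P')$ is tame of dimension at most $e$;*

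(b) *$\dim(\omega(P')\cap A)\le e+a-n$;*

(c) *the points with more than one preimage in $P'$ form a set of dimension at most $2e-n$, and if $3e<2n$ no point has three.*

*Moreover:*

(d) *If $A$ is compact, $a\le n-3$, $O$ is a neighborhood of $A$, and $\nu>0$, then there is a neighborhood $O'$ of $A$ such that every map of a polyhedron of dimension less than $n-a$ can be $\nu$-homotoped off $\overline{O'}$ without moving points outside $O$.*

*Proof.* Restriction of maps to a compact subset of $P'$ is open, so we may assume $P'$ compact. DDP gives a dense sequence of disjoint embeddings $D^2\to X$. Their union $D$ is tame. By the decomposition theorems of dimension theory there is a $\sigma$-compact $F\subset X-D$ with $\dim F<n-e$ and $\dim(X-F)\le e$. It is tame because it misses $D$. A generic $\omega$ misses $D\cup F$, which proves (a).

For (b), let $\omega$ miss a $\sigma$-compact $A'\subset A$ with $\dim A'<n-e$ and $\dim(A-A')\le e+a-n$. For (c), apply (a) and (b) successively to two or three disjoint compact subsets of $P'$. The resulting conditions are dense and $G_\delta$, and countably many choices of subsets suffice.

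For (d), dominate $X$ finely by a finely triangulated polyhedron whose $(n-a-1)$-skeleton is mapped off $A$. Deform the given map into the image of this skeleton, and taper the deformation to be stationary outside $O$. ∎

***Gaining control in one coordinate.*** The main step is the following. We use the maximum norm on $\mathbb R^N$.

**Proposition.** *There is a constant $C=C(n,N)$ with the following property. Let $B$ be a union of faces of $\prod_{i=1}^N[0,l_i]$, where $l_i\ge C$ and $T=l_N$ is an integer. Let $X,Y\in\mathcal D_n$ and let $p:Y\to B$ be a $UV^k$-map. If $f:X\to Y$ is a $1$-equivalence over the first $N-1$ coordinates, then it is $C$-homotopic over those coordinates to a $C$-equivalence over $\mathbb R^N$.*

The point is that $C$ does not depend on $T$.

During the proof, *bounded* means bounded in terms of $n$ and $N$. The letter $C$ denotes such a bound and may grow from line to line. The $l_i$ are assumed to exceed the finitely many bounds that occur. Distances in $Y$ and $X$ are measured in $\mathbb R^N$, by $p$ and by $q=pf$. The last coordinate is the *height*, and the others are *horizontal*. Every map $f$ considered will be a horizontally bounded equivalence.

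For a space $W$ mapping to $\mathbb R^N$, write $W(U)$ for the preimage of $U$. Write $U^C$ for the $C$-neighborhood of $U$. We call $W$ *boundedly $j$-connected* if spheres of dimension at most $j$ and bounded diameter bound disks of bounded diameter.

A *box* is a set $U_0\times J$, where $U_0$ is a product of open intervals of bounded length and $J$ is an open interval of one of four kinds. It is a *cube* if $J$ has bounded length, a *lower box* if $J=(-\infty,c)$, an *upper box* if $J=(c,\infty)$, and a *column* if $J=\mathbb R$. A cube meets $B$ in an empty or star-shaped set, and every box meets $B$ in a set with contractible components. By (A), $Y(U)$ is therefore $k$-connected or empty for a cube, and orientable for every box.

Since $f$ has degree one, it is onto on homology over every open set. Put
$$K_j(U)=\ker\big(H_jX(U)\to H_jY(U)\big)\cong H_{j+1}(Y(U),X(U)),$$
where the pair is formed with the mapping cylinder. These groups have Mayer–Vietoris sequences. For boxes, duality identifies $K_j(U)$ with the cokernel $K_c^{n-j}(U)$ in compactly supported cohomology, naturally in $U$. A family of groups is *negligible* on a kind of box if, for some bounded $C$, passing from $U$ to $U^C$ induces zero. Negligibility of $K_j$ is unaffected by bounded homotopies of $f$.

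Replace $X$ and $Y$ by mapping cylinder neighborhoods in $\mathbb R^{2n+3}$ [Q1], triangulate finely, and take the desuspended mapping cone of a simplicial approximation to $f$. This gives a finite based free chain complex $K_*$ of bounded dimension. Its basis elements have positions in $B$, and $\partial$ moves them by at most $1$. Chains and cochains supported in $U$ compute $K_*(U)$ and $K_c^*(U)$, up to bounded enlargement of $U$.

Suppose $K_j$ is negligible on a kind of box for $j\le j_0$. Choose $\Gamma e$ inductively to bound $e-\Gamma\partial e$, for each basis element $e$. This gives a *partial contraction*: $\partial\Gamma+\Gamma\partial=1$ through degree $j_0$. It is bounded in the case of cubes, and horizontally bounded in all cases. For lower boxes it raises height by a bounded amount at most. The same construction applies to cochains, descending from the top degree. Since $K_*$ is negligible on columns, it has a horizontally bounded contraction $G$.

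**Lemma 2.** (a) *If $K_j$ is negligible on upper boxes for $j\le n-d-2$, there are horizontally bounded maps $\Lambda:K_j\to K_{j+1}$, $j\ge d+1$, raising height by a bounded amount at most, with $\partial\Lambda\partial=\partial$ in degrees $\ge d+2$.*

(b) *If $X$ is boundedly $k$-connected, then $f$ is $UV^k(C)$ over $\mathbb R^N$.*

(c) *If $X$ is boundedly $1$-connected and all $K_j$ are negligible on lower boxes, then $f$ is a bounded equivalence.*

*Proof.* (a) By duality, $K_c^j$ is negligible on upper boxes for $j\ge d+2$. Transpose the resulting partial contraction of cochains.

(b) The groups $H_jX(U)$ (reduced if $j=0$), and hence $K_j(U)$, are negligible on cubes for $j\le k$. Apply (D) to concentric cubes and induct over the skeleta of a fine triangulation.

(c) There is a horizontally bounded contraction raising height by a bounded amount at most. Its transpose shows that $K_c^*$, and therefore $K_*$, is negligible on upper boxes. The exact sequence
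$$K_{j+1}(U_0\times\mathbb R)\to K_j(U_0\times(a,b))\to K_j(U_0\times(-\infty,b))\oplus K_j(U_0\times(a,\infty))$$
gives negligibility on cubes. As in (b), polyhedral pairs of any bounded dimension now lift up to bounded homotopy. Applied to the polyhedral models of $Y$ and $X\times I$, this produces the inverse and the homotopies. ∎

***The telescope.*** Until the end of Lemma 4, assume that $f$ is a $UV^k$-map. Then $K_j(U)=0$ for $j<d$. For a cube meeting $B$, the space $X(U)$ is $k$-connected and
$$\pi_{d+1}(Y(U),X(U))\cong K_d(U).$$
A bounded partial contraction $\Gamma$ in degrees below $d$ gives a bounded projection $\zeta=1-\Gamma\partial$ of $K_d$ onto its cycles. We treat two cases together.

*Case I.* No further assumption is made, and $G'=G$.

*Case II.* The hypothesis of Lemma 2(a) holds, and $G'=(1-\partial\Lambda)G$ on $K_d$.

In both cases $\partial G'z=z$ for $d$-cycles $z$. In Case II we also have $G'\partial x=(1-\partial\Lambda)x$ for $x\in K_{d+1}$.

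Choose a bounded $\Delta$ much larger than the bounds for $\zeta$ and $\Lambda$. Put $c_i=i\Delta$, and let $R$ be the largest index with $c_R\le T-2$. For $1\le i\le R$ let $E_i$ be the projection onto basis elements of height at least $c_i$, and put $E_i=0$ for $i>R$. For a $d$-cycle $z$ supported below $c_i-1$, $i\le R$, set
$$S_iz=\partial E_iG'z=z-\partial(1-E_i)G'z, \tag{1}$$
and set $S_i=0$ for $i>R$. The two expressions show that $S_iz$ is supported within $1$ of the level $c_i$, and is homologous to $z$ below $c_i$. Also $S_iz-S_{i+1}z$ bounds the chain $(E_i-E_{i+1})G'z$, which lies within a bounded distance of that level. All these operations are horizontally bounded. In Case II,
$$S_j\partial x=0\ \text{ if $x$ is supported below } c_{j-1},\qquad\text{hence}\qquad S_jS_iz=S_jz\quad(j>i). \tag{2}$$

Put $F_1=0$, and $F_i=0$ for $i>R$. For $1\le i<R$ define $F_{i+1}\subset K_d$ and $\phi_i:F_i\to F_{i+1}$ as follows, and put $\phi_R=0$.

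- In Case I, $F_{i+1}$ is spanned by the basis elements within $1$ of one of the levels $c_1,\dots,c_i$, and $\phi_i$ is the inclusion.
- In Case II, $F_{i+1}$ is spanned by the basis elements within $1$ of the level $c_i$, and $\phi_i=S_i\zeta$.

In Case II, (2) gives
$$\phi_j\cdots\phi_i=S_j\zeta\qquad(i\le j<R). \tag{3}$$
So in both cases all composites of the $\phi_i$ have one common horizontal bound. Put $z_i=S_i\zeta$ on $F_i$. In both cases $z_{i+1}\phi_i=S_{i+1}\zeta$. Hence, for a basis element $e$ of $F_i$, the cycle $z_ie-z_{i+1}\phi_ie$ bounds in a cube at level $c_i$ over $e$.

Let $B'=\{b:b\times[0,T]\subset B\}$. The basis elements of the $F_i$ lie over $B'$. Let $L_0$ be the product of $[0,T]$ with the $k$-skeleton of a fine triangulation of $B'$. Since $q$ is $UV^k$, there is a map $\sigma:L_0\to X$ with $q\sigma$ within $1$ of the inclusion.

For each $i$ and each basis element $e$ of $F_i$, wedge onto $L_0$ a $(d+1)$-disk at a point of height $c_i$ horizontally near $e$. Denote its boundary sphere again by $e$. Map the disk and sphere to $(Y,X)$ so as to represent $z_ie$ in a cube.

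Joining such disks by bounded paths in $L_0$, form a map of a $(d+1)$-disk representing $e-\phi_ie$. Its image in $\pi_{d+1}(Y(U),X(U))$ vanishes for a suitable cube $U$. Attach a $(d+2)$-disk along one boundary hemisphere by this map, and call the other hemisphere $\hat e$. The nullhomotopy extends the map to $Y$ over the new disk, and the map to $X$ over $\hat e$.

Let $L$ be the union of $L_0$, the spheres $e$, and the $(d+1)$-cells $\hat e$, and let $\ell:L\to X$ be the resulting map. The larger complex containing all the disks deforms boundedly onto $L_0$. Let $r:L\to L_0$ be the resulting retraction, and measure distances in $L$ by $r$. We record three properties.

(T1) $f\ell$ is boundedly homotopic to $f\sigma r$.

(T2) Maps of $k$-dimensional polyhedra into $L$ deform boundedly into $L_0$. In particular, $L$ is boundedly $(k-1)$-connected.

(T3) For $y\in F_i$ put $\beta(y)=\hat y+\widehat{\phi_iy}+\widehat{\phi_{i+1}\phi_iy}+\cdots$. This chain is horizontally near $y$, and $\partial\beta(y)=y$. Let $V$ be a lower box with top $c>0$, and let $\tilde V$ be its column. After bounded enlargement, a class in $H_j(L(\tilde V),L(V))$ vanishes if $j\ne d+1$. If $j=d+1$, it either vanishes or is represented by some $\beta(y)$, where $y\in F_i$ is horizontally near $V$ and $c_i\le c+C$.

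The first two are clear from the construction. For (T3), let $L_i$ consist of $L_0$, the spheres of index at most $i$, and the cells of index less than $i$. Choose the least $i\ge 1$ with $L(V)\subset L_i$. The chain complex of $(L,L_i)$ is
$$\bigoplus_{m\ge i}\hat F_m\longrightarrow\bigoplus_{m>i}F_m,\qquad \hat y\mapsto y-\phi y .$$
It has the horizontally bounded section $\beta$, and its cycles are the $\beta(y)$ with $y\in F_i$. The remaining contribution, from $L_i$, vanishes because $L_0$ can be pushed down vertically.

**Lemma 3.** *After an arbitrarily small change of $\ell$, there is a tame compactum $A\supset\ell(L)$ of dimension at most $d+1$ with the following property. Every neighborhood $O'$ of $A$ contains a neighborhood $O''$ whose inclusion is boundedly homotopic, within $O'$, to $\ell\rho$ for some map $\rho:O''\to L$.*

*Proof.* Make $\ell$ generic in the sense of Lemma 1. We consider compacta $P\subset X\times\mathbb R^M$, with projection $\omega:P\to X$, having these properties.

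1. $P$ contains $L$, and $\omega|L=\ell$. The multiplicative monoid $[0,1]$ acts on $P$, fixing $L$ pointwise, with $0\cdot P=L$. Writing $\rho(x)=0\cdot x$, the homotopy $\omega(u\cdot x)$ from $\ell\rho$ to $\omega$ is bounded.
2. $\omega(P)$ is tame of dimension at most $d+1$. The fibers of $\omega$ with more than one point lie over a set of dimension at most $s$.
3. Each nonconvex fiber consists of two points. These fibers lie over a $\sigma$-compact set of dimension at most $s'$.

Since $3(d+1)<2n$, we may start with $P=L$ and $s'=s$. We show how to lower $s'$ when $s'\ge0$.

Let $P^+$ be the fiberwise convex hull of $P$. It is compact, and $\dim(P^+-P)\le s'+1$. Since $s\le k-1$, (T2) allows us to extend $\rho$ to $P^+$, keeping $\ell\rho$ boundedly close to $\omega$. This is the usual extension: first to a neighborhood of $P$, and then cell by cell over a nerve.

Form $P^*$ by attaching $P^+\times[0,1]$ to $P$, identifying $(x,u)$ with $u\cdot x$ for $x\in P$, and $(x,0)$ with $\rho(x)$ for all $x$. It contains $P^+=P^+\times1$, and it carries the action $u'\cdot(x,u)=(x,u'u)$. The set $P^*-P^+=(P^+-P)\times(0,1)$ has dimension at most $s'+2\le k+1$. Because $X$ is boundedly $k$-connected, $\omega$ extends from $P^+$ to $P^*$ so that property 1 holds.

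Make this extension generic. The new part then has tame image of dimension at most $s'+2\le d+1$. It is embedded, because $2(s+2)<n$. It misses the images of the old nondegenerate fibers, because $2s+2<n$. It meets $\omega(P)$ in a set of dimension at most
$$(s'+2)+(d+1)-n\le s'-1 .$$
Extend the $\mathbb R^M$-coordinate to $P^*$, and add Euclidean coordinates which vanish on $P^+$ and embed $P^*/P^+$. Then $P^*$ has properties 1–3 with $s'-1$ in place of $s'$.

After at most two steps all fibers are convex. Put $A=\omega(P)$. Given $O'$, extend $\rho$ and the homotopy in property 1 to a neighborhood $\Omega$ of $P$ in $X\times\mathbb R^M$. Do this so that the homotopy is bounded, stays in $O'$, and joins $\ell\rho$ to the projection. Since $P$ is compact with convex fibers, $\Omega$ contains the fiberwise convex hull of a smaller open neighborhood of $P$. A partition of unity gives a section of that hull over a neighborhood $O''$ of $A$. Compose the homotopy with this section. ∎

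**Lemma 4.** *The map $f$ can be changed by a horizontally bounded homotopy so that $X$ is boundedly $(n-d-3)$-connected and $K_j$ is negligible on lower boxes, for $j\le d$ in Case I and for all $j$ in Case II.*

*Proof.* Write $q=(q_0,t)$. By Lemma 3 and (T1), on the closure of a neighborhood $O_T$ of $A$ the map $f$ is boundedly homotopic to a map factoring through $f\sigma:L_0\to Y$. Follow this homotopy by sliding down $L_0$. We obtain $H:\overline{O_T}\times[0,T]\to Y$ such that $H(x,T)=f(x)$ and
$$pH(x,u)\ \text{ is within $C$ of }\ \big(q_0(x),\min(t(x),u)\big).$$

Use Lemmas 3 and 1(d) to choose successively open neighborhoods $O_{T-1},\dots,O_0$ of $A$, with $\overline{O_{i-1}}\subset O_i$, such that:

(i) the inclusion $O_{i-1}\to O_i$ is boundedly homotopic within $O_i$ to a map factoring through $\ell$;

(ii) maps of polyhedra of dimension at most $n-d-2$ can be pushed off $\overline{O_{i-1}}$ without moving points outside $O_i$, by a homotopy of size at most $1$ which keeps $O_m$ inside $O_{m+1}$ for every $m\ge i$.

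Here $O_{T+1}=X$. Let $\lambda=\lambda_1+\dots+\lambda_T$, where $\lambda_i:X\to[0,1]$ is $0$ on $O_{i-1}$ and $1$ off $O_i$. Define
$$f'(x)=H(x,\lambda(x))\ \text{ on } O_T,\qquad f'=f\ \text{ elsewhere.}$$
The homotopy from $f$ to $f'$ is horizontally bounded. Up to a bounded error, $pf'$ equals $(q_0,\min(t,\lambda))$. Write $X'$ for $X$ with this last map to $\mathbb R^N$.

*Connectivity.* Let $\gamma:S^j\to X'(U_0\times(a,b))$, where $j\le n-d-3\le k$, the numbers $a,b$ are integers, and $b-a$ is bounded. On $\gamma$ we have $t>a$ and $\lambda>a$. The points with $t\ge b$ lie in $O_b$.

By (i) and (T2), deform these points boundedly within $O_{b+1}$ into $\ell(L_0)$, and then slide them down to height $b$. Taper this deformation between $t=b$ and $t=b+1$. (Omit it if $b\ge T-2$.) The sphere now lies over a cube for the original map $q$, so it bounds a disk over a larger cube.

Altogether $\gamma$ bounds a disk horizontally near $U_0$ on which $t>a-C$, and each point of which has $t<b+C$ or lies in $O_{b+1}$. If $a>0$, use (ii) to push the disk off $O_{a-1}$. This does not move $\gamma$. The disk then has bounded diameter in $X'$.

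*Homology.* Let $V$ be a lower box with integral top $c>0$ and column $\tilde V$. Let $\xi\in H_jX'(V)$ map to zero in $Y(V^C)$. We must show that $\xi$ dies after bounded enlargement of $V$. If $c$ is within a bounded distance of $T$, or exceeds it, this follows from negligibility on columns. So we may assume that all levels used below have index less than $R$.

With $W=\{\lambda<c\}$ we have $X'(V)=X(V)\cup W(\tilde V)$, where $W$ is measured by $q$. By excision,
$$H_j(X'(V),X(V))=H_j(W(\tilde V),W(V)).$$
By (i) and (T3), the image of $\xi$ in this group dies after enlargement if $j\neq d+1$.

Suppose $j=d+1$, so that we are in Case II. If the image does not die, it becomes $\ell_*\beta(y)$ for some $y\in F_i$. Its boundary is zero, since it comes from an absolute class. Thus $z_iy$ bounds in $K_*$ below $c_{m-1}$, for some $m>i$ with $m-i$ bounded. By (2) and (3),
$$\phi_m\cdots\phi_iy=S_m\zeta y=S_mz_iy=0 .$$
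So $\beta(y)$ lies below height $c+C$, and the relative class dies in this case too.

Therefore $\xi$ comes from $H_jX(V^C)$. On $X(V^C)$ the homotopy from $f$ to $f'$ stays over a bounded enlargement of $V$. So $\xi$ comes from $K_j(V^C)$, for a larger $C$. There are three possibilities.

- If $j<d$, this group is zero.
- If $j>d$, in Case II, a representing cycle satisfies $z=\partial Gz$. Hence $z=\partial\Lambda z$, and the class dies after enlargement.
- If $j=d$, choose $c_i\le c+C$ so that a representing cycle $z$ lies below $c_i-1$. By (1), $z$ is homologous to $y=S_iz\in F_{i+1}$, and then to $z_{i+1}y$. In $X$ this last class is the boundary of $\ell_*\beta(y)$. That chain is horizontally near $V$ and lies in $A$, where $\lambda=0$. So it lies in $X'(V^C)$, and $\xi$ dies. ∎

*Proof of the Proposition.* By (B), applied over the horizontal coordinates, we may assume that $f$ is $UV^k$. If $n$ is odd, then $n-d-2=d-1$, so we are in Case II.

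If $n$ is even, then $n-d-2=d$ and $n-d-3=k$. Apply Case I of Lemma 4 with the height reversed. Afterwards $K_j$ is negligible on upper boxes for $j\le d$, and $X$ is boundedly $k$-connected. By Lemma 2(b) and (B), a bounded homotopy makes $f$ a $UV^k$-map again. We are now in Case II.

Finally, apply Case II of Lemma 4. Since $n-d-3\ge1$, Lemma 2(c) shows that the result is a bounded equivalence. ∎

Rescaling the coordinates gives the form we shall use. Let $B$ be a union of faces of $[0,1]^N$, and let $Y\to B$ be $UV^k$. Suppose $f$ is an equivalence with control $\delta_i\le 1/C$ in the $i$th coordinate, for all $i\ne i_0$. Then a homotopy makes the control in coordinate $i_0$ as small as we please. In each other coordinate, both the homotopy and the new equivalence have control $C\delta_i$. We call this *squeezing* the coordinate $i_0$.

***Moving the control map.*** We first note that for $Z\in\mathcal D_n$ and any $\nu>0$ there is a map $u:Z\to Q$ whose graph $(1,u):Z\to Z\times Q$ is $UV^k(\nu)$. To find it, apply (B) over $Z$ to the inclusion $Z\to Z\times I^m$, with $m$ large. This gives a $UV^k$-map whose first coordinate is as close as we please to the identity. Let $u$ be its second coordinate.

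**Lemma 5.** *Given $\tau:Z\to[0,1]$ and $\eta>0$, there is a $\nu>0$ such that, whenever $(1,u)$ is $UV^k(\nu)$, the map*
$$\Phi:Z\times Q\to Z\times Q,\qquad \Phi(z,v)=\big(z,(1-\tau(z))u(z)+\tau(z)v\big),$$
*is $UV^k(\eta)$.*

*Proof.* Let $(a,b):P\to Z\times Q$ have the lift $(a,v_0)$ on $P_0$. Extend $(ua,v_0)$ to a map $P\to Q\times Q$, and interpolate linearly so that it equals $(b,b)$ outside a small neighborhood of $P_0$. The resulting map $(u',v)$ makes $(1-\tau a)u'+(\tau a)v$ as close as we please to $b$.

Lift $(a,u')$ approximately through $(1,u)$, rel $P_0$, to a map $a':P\to Z$. Then $\Phi(a',v)$ is close to $(a,b)$, by an amount depending only on $\nu$ and $\tau$, and agrees with it on $P_0$. Close maps into the compact ANR $Z\times Q$ are homotopic by small relative homotopies. ∎

*Proof of Theorem 3.* It suffices to produce a $(4n+6)\varepsilon$-homotopy over $Z$.

*Choice of $\delta$.* Since $\dim Z=n$, there is a partition of unity $\psi_0,\dots,\psi_n$ on $Z$ in which each support is a finite disjoint union of compacta of diameter less than $\varepsilon$. By (C), choose a homeomorphism $\theta:Z\times Q\to B\times Q$, and let $\pi:Z\times Q\to B$ be its first coordinate. The *size* of $W\subset B$ is the diameter of the projection of $\pi^{-1}(W)$ to $Z$. By absorbing finitely many coordinates of $Q$ into $B$, we can make the sizes of all points as small as we please.

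Triangulate $B$. Call a vertex *$j$-free* if its open star meets $\pi(\operatorname{supp}\psi_j\times Q)$, and *$j$-protected* otherwise. Every vertex is $j$-free for some $j$. If points have small enough size and the triangulation is fine enough, then each open star has size less than $2\varepsilon$. So does each component of the union of the open stars of the $j$-free vertices, for each $j$.

Divide the barycentric coordinates by their maximum. This identifies $B$ with a union of faces of $[0,1]^N$, with one coordinate for each vertex. We have:

($*$) *A path in $B$ along which each $j$-protected coordinate varies by less than $1/2$ has size less than $2\varepsilon$.*

Indeed, if some protected coordinate reaches $1/2$, the path stays in an open star. Otherwise the largest coordinate is always free, and the path stays in the union of the free open stars.

Let $C\ge3$ be the squeezing constant for $N$ coordinates, and put $\kappa=C^{-N-2}$. Give $Q$ its usual metric, of diameter $1$. Choose $m$ so that moving the $Q$-coordinate by at most $1/m$ moves $\pi$ by at most $\kappa/2$. Put $M=(n+1)m$. Define functions $0=\tau_0,\tau_1,\dots,\tau_M=1$ on $Z$ by adding $\psi_0/m$ at each of the first $m$ steps, $\psi_1/m$ at each of the next $m$ steps, and so on.

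Below, $O(\eta)$ denotes a multiple of $\eta$ by a factor depending only on $n,N,m$. Choose $\eta>0$ so that all such quantities which occur are less than $\kappa/2$. By Lemma 5, choose $u:Z\to Q$ so that the maps $\Phi_i$ defined by $u$ and $\tau_i$ make every $\pi\Phi_i$ a $UV^k(\eta/2C_0)$-map. Finally, choose $\delta$ so that $\pi\circ(1,u)$ takes sets of diameter at most $\delta$ to sets of diameter at most $\eta$. These choices depend only on $Z$ and $\varepsilon$.

*The control maps.* Now let $\chi,f,\mu$ be given. By (C), there is a homeomorphism $Y\times Q\to B\times Q$ whose $B$-coordinate is within $\eta$ of $\pi\circ(\chi\times1)$. Compose it with a projection to obtain a cell-like map $\pi':Y\times Q\to B\times I^{N'}$. Choose $N'$ and $\mu'>0$ so that any set whose $\pi'$-image has diameter at most $3\mu'$ projects to a set of diameter at most $\mu$ in $Y$.

Choose $w:Y\to Q$ with $(1,w)$ a $UV^k(\nu)$-map, and put
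$$\bar p_i=\pi\circ\Phi_i\circ(\chi,w):Y\to B .$$
If $\nu$ is small enough, (B) gives $UV^k$-maps $p_i$ within $\eta$ of $\bar p_i$ for $i<M$. It also gives a $UV^k$-map $p^*:Y\to B\times I^{N'}$ within $\min(\eta,\mu')$ of $\pi'\circ(1,w)$. Let $p_M$ be the $B$-coordinate of $p^*$. It is $UV^k$ and lies within $2\eta$ of $\bar p_M$.

*The homotopy.* Since $\bar p_0=\pi\circ(1,u)\circ\chi$, the map $f$ is an $O(\eta)$-equivalence for $p_0$. Suppose inductively that it has been made an $O(\eta)$-equivalence for $p_{i-1}$, and that step $i$ adds $\psi_j/m$.

The maps $\bar p_{i-1}$ and $\bar p_i$ have the same $j$-protected coordinates, and their other coordinates differ by at most $\kappa/2$. So for $p_i$ the map $f$ has control $O(\eta)$ in the protected coordinates and $3\kappa$ in the free ones. Squeeze the free coordinates in turn, each to control $\eta$. This is allowed because $3\kappa C^N\le1/C$. The result is an $O(\eta)$-equivalence for $p_i$, and the protected coordinates vary by $O(\eta)$ during the homotopy.

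The $m$ steps belonging to one index $j$ form a *round*. All the $\bar p_i$ in a round have the same protected coordinates. By ($*$), the homotopy in each round is therefore a $2\varepsilon$-homotopy over $Z$. After $n+1$ rounds, $f$ is an $O(\eta)$-equivalence for $p_M$.

Keep $p_M$ fixed and perform $n+1$ more rounds. In the $j$th, squeeze the $j$-free coordinates to control $\nu'<\eta$. Each round is again a $2\varepsilon$-homotopy over $Z$, by ($*$). Every coordinate is squeezed at least once, so $f$ becomes a $C^{N(n+1)}\nu'$-equivalence over $B$. Here $\nu'$ is arbitrarily small.

Finally, squeeze the last coordinate of $B\times I$, then of $B\times I^2$, and so on, using the projections of $p^*$. The constants in these $N'$ steps do not depend on $\nu'$. If $\nu'$ and the new controls are small enough, we obtain a $\mu'$-equivalence for $p^*$, by a homotopy which moves the $B$-coordinates by less than $\eta$. This is one more $2\varepsilon$-homotopy over $Z$.

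The resulting map is a $3\mu'$-equivalence for $\pi'\circ(1,w)$, and hence a $\mu$-equivalence over $Y$. ∎

***From equivalences to homeomorphisms.***

*Proof of Theorem 2 and Corollary 2.* Apply Theorem 3 repeatedly with $Z=Y$, using a summable sequence of $\varepsilon$'s and taking each $\mu$ to be the next $\delta$. The maps converge, and the limit is a $\nu$-equivalence for every $\nu>0$. By (A), it is cell-like. Thus sufficiently fine equivalences to $Y$ are close to cell-like maps, and it remains to prove Corollary 2.

Let $\chi:X\to Y$ be cell-like and let $\nu>0$. We claim that there is a cell-like $g:Y\to X$ with $\chi g$ within $\nu$ of the identity. The map $\chi$ has inverses which are arbitrarily fine equivalences over $Y$. By Theorem 3, a homotopy that is small over $Y$ changes such an inverse to an arbitrarily fine equivalence over $X$. By the preceding paragraph, this is close to a cell-like map, which proves the claim.

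Apply the claim to $g$. We obtain a cell-like $\chi':X\to Y$ with $g\chi'$ as close as we please to the identity. The fibers of $\chi'$ are then arbitrarily small. Comparing both maps with $\chi g\chi'$ shows that $\chi'$ is within $2\nu$ of $\chi$.

By (A), the cell-like maps $X\to Y$ form a closed set in the complete space of maps. We have shown that those with fibers of diameter less than $1/i$ form a dense subset, and this subset is open. By Baire's theorem the homeomorphisms are dense. ∎

For Theorem 1 we need fine equivalences which move a given point.

**Lemma 6.** *Let $A$ be a tame arc from $x$ to $y$ in $X\in\mathcal D_n$, and let $\mu>0$. There is a $\mu$-equivalence $h:X\to X$ with $h(x)=y$ which moves no point by more than $\operatorname{diam}A+\mu$.*

*Proof.* Let $\nu>0$. Identify $A$ with $[0,T]$, with $y=0$ and $x=T$, where $T$ is an integer so large that subarcs of length one have diameter less than $\nu$. Choose $g:X\to X$, $\nu$-homotopic to the identity, which retracts the closure of a neighborhood $O_T$ of $A$ onto $A$.

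Choose $O_{T-1},\dots,O_0$ and $\lambda$ as in Lemma 4, with two changes. In (i), the inclusion is $\nu$-homotopic within $O_i$ to $g$. In (ii), the polyhedra have dimension at most $n-2$ and the pushes have size at most $\nu$. Put $O_i=\emptyset$ for $i<0$. Define
$$h=\min(g,\lambda)\ \text{ on } O_T,\qquad h=g\ \text{ elsewhere.}$$
Then $h(A)=\{y\}$, the map $h$ is homotopic to the identity, and it moves points by at most $\operatorname{diam}A+\nu$.

Let $\gamma:S^j\to X$ with $j\le n-3$, and put $D=h\gamma(S^j)$. Let *near* mean within a distance tending to zero with $\nu+\operatorname{diam}D$. We show that $\gamma$ bounds a disk whose $h$-image is near $D$.

If $D$ misses $A$, then $\gamma$ misses $O_T$ and is near $D$. Contract it near $D$, and push the disk off $O_{T-1}$. On this disk $h$ is near $g$, as required.

Otherwise, let $[a,b]$ be the smallest subarc with integral ends containing $D\cap A$. It is near $D$. The sphere $\gamma$ misses $O_{a-1}$. Each of its points is near $D$, or lies in $O_{b+1}$ and has $g>b$. Deform the latter points within $O_{b+2}$ into $A$ and slide them down to $b$, tapering between $g=b$ and $g=b+1$. (Omit this if $b\ge T-3$.) Contract the result near $D$, and push the whole disk off $O_{a-2}$.

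On this disk $\lambda\ge a-2$. Each of its points is near $D$, or lies in $O_{b+3}$ near the subarc $[b,T]$. In either case $h$ carries the point near $D$.

Now argue as in Lemma 2, with small open subsets of $X$ in place of boxes and small enlargements in place of bounded ones. The kernel homology of $h$ is negligible in degrees at most $n-3$. By duality, the kernel cohomology is negligible in degrees at least $3$. Transposing a partial contraction shows that the kernel homology is negligible in those degrees too. We have also proved the required local simple connectivity. By (D), $h$ is a $\mu$-equivalence once $\nu$ is small enough. ∎

*Proof of Theorem 1.* By Lemma 1, any two points of $X$ are joined by a tame arc, and nearby points are joined by a small one. Let $\mathcal H$ be the homeomorphism group of $X$, with a complete metric. Lemma 6 and Theorem 2 give two facts.

First, every orbit of $\mathcal H$ is dense. Second, if $W\subset\mathcal H$ is open and $h\in W$, then $\overline{Wx}$ is a neighborhood of $h(x)$, for each $x\in X$.

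Fix $x,y\in X$. We construct nonempty open sets $W_i,W_i'\subset\mathcal H$ such that $\overline{W_ix}\cap\overline{W_i'y}$ contains a nonempty open set $\Omega_i$. Start with $W_0=W_0'=\mathcal H$ and $\Omega_0=X$.

Given stage $i$, choose $h\in W_i$ with $h(x)\in\Omega_i$. Choose a neighborhood $W_{i+1}$ of $h$, of diameter less than $2^{-i}$, with closure in $W_i$. By the second fact, $\overline{W_{i+1}x}$ contains a nonempty open subset $\Omega$ of $\Omega_i$. Choose $h'\in W_i'$ with $h'(y)\in\Omega$, and choose $W'_{i+1}$ around $h'$ in the same way. Then $\overline{W'_{i+1}y}$ contains a nonempty open subset $\Omega_{i+1}$ of $\Omega$.

The two sequences shrink to homeomorphisms $h_\infty$ and $h'_\infty$ with $h_\infty(x)=h'_\infty(y)$. The homeomorphism $(h'_\infty)^{-1}h_\infty$ carries $x$ to $y$. ∎
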